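\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\vbl}{vbl}
\newcommand{\eps}{\epsilon}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title[Quasi-isometric embeddings into Kazhdan groups]{Quasi-isometric embeddings into Kazhdan groups and groups with Loewner boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

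\begin{document}

\begin{abstract}
We prove that every infinite Kazhdan group with the rapid decay property contains a quasi-isometrically embedded hyperbolic plane, which answers a question of Papasoglu for these groups. Hyperbolic Kazhdan groups contain much more. An infinite hyperbolic group with the fixed point property on $L^p$, $p\geq2$, contains a quasi-isometric copy of every hyperbolic group whose boundary has topological dimension one and conformal dimension at most $p$. When the target has $Q$-Loewner boundary, $Q>2$, we determine exactly which hyperbolic groups with one-dimensional boundary embed in it.

The embeddings between boundaries are found by redrawing graphs along random curves, one scale at a time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

Papasoglu asked whether every one-ended finitely presented group contains a quasi-plane, that is, a uniformly embedded complete Riemannian plane of bounded geometry (see \cite{BK}). For hyperbolic groups this holds in a strong form.

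\begin{theorem}[Bonk--Kleiner \cite{BK}]\label{thm-bk}
The hyperbolic plane $\HH^2$ embeds quasi-isometrically in every hyperbolic group that is not virtually free.
\end{theorem}

This leaves two problems. One is to find planes without assuming hyperbolicity. The other is to decide which hyperbolic groups, besides surface groups, embed quasi-isometrically in a given hyperbolic group.

For the first problem, we replace negative curvature by two analytic hypotheses. Finite presentability is not needed.

\begin{theorem}\label{thm-plane}
Every infinite group with Kazhdan's property (T) and the rapid decay property contains a quasi-isometrically embedded copy of $\HH^2$.
\end{theorem}

This can be viewed as a two-dimensional counterpart of the theorem of Benjamini and Schramm that non-amenable groups contain quasi-isometrically embedded trivalent trees \cite{BenS}.

We turn to the second problem. A quasi-isometric embedding $H\to G$ of hyperbolic groups induces a quasisymmetric embedding $\bdry H\to\bdry G$. Hence neither the topological dimension nor the conformal dimension of the boundary can drop. Obstructions of this kind have been studied in depth \cite{Pan,HMT}, but constructions are scarce. As far as we know, the one-ended spaces previously built in general hyperbolic targets are planes and round trees, the latter being bounded by Cantor families of arcs \cite{Mac10,HM}. Pansu lists various explicit embeddings between Bourdon's buildings in \cite{Pan}.

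We prove general converse statements when $\bdry H$ is one-dimensional, as it is for one-ended small cancellation groups and random groups. Recall that a group has \emph{property $FL^p$} if each of its affine isometric actions on an $L^p$ space has a fixed point. For $p=2$ this is property (T).

\begin{theorem}\label{thm-main}
Let $G$ be an infinite hyperbolic group with property $FL^p$, where $p\geq2$. Let $H$ be a hyperbolic group with $\dim\bdry H\leq1$ and $\Cdim\bdry H\leq p$. Then $H$ embeds quasi-isometrically in $G$.
\end{theorem}

Bourdon showed that such a group $G$ has $\Cdim\bdry G\geq p$ \cite{Bou}. Theorem~\ref{thm-main} turns this inequality into a universal property of $G$. Infinite hyperbolic groups with property $FL^p$ exist for every $p$, see \cite{DM}.

\begin{example}
Let $H$ be a convex cocompact Kleinian group of infinite covolume. Its limit set is a porous subset of $S^2$, so it has topological dimension at most one and conformal dimension less than two. Thus $H$ embeds quasi-isometrically in every infinite hyperbolic group with property (T).
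\end{example}

For Loewner targets the same method reaches the conformal dimension itself, and no group action is required. By a \emph{$Q$-Loewner space} we mean a compact, Ahlfors $Q$-regular space that is $Q$-Loewner in the sense of \cite{HK}.

\begin{theorem}\label{thm-loewner}
Let $Z$ be a $Q$-Loewner space with $Q>2$. Every compact metric space of Nagata dimension at most one and Assouad dimension less than $Q$ admits a power quasisymmetric embedding in $Z$.
\end{theorem}

\begin{corollary}\label{cor-iff}
Let $G$ be a hyperbolic group whose boundary is quasisymmetric to a $Q$-Loewner space, with $Q>2$. Let $H$ be a hyperbolic group with $\dim\bdry H\leq1$. Then $H$ embeds quasi-isometrically in $G$ if and only if either $\Cdim\bdry H<Q$, or $H$ is quasi-isometric to $G$.
\end{corollary}

Both statements fail for $Q=2$. The round sphere contains no Menger curve, while the boundaries of Bourdon's buildings include Menger curves of conformal dimension less than two \cite{BP}.

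We do not answer Papasoglu's question in general, and we do not know whether rapid decay can be dropped from Theorem~\ref{thm-plane}. Nor do we show, for an arbitrary $G$, that the bound $p$ in Theorem~\ref{thm-main} can be raised towards $\Cdim\bdry G$.

The proofs have two parts. First, the fixed point property lets us replace each edge of a Cayley graph by a random path that is very spread out in $\ell^q$, where $q$ is the conjugate exponent. Rapid decay lets us iterate this replacement. The result is a random plane with few self-intersections, and the Lov\'asz local lemma removes them. In a hyperbolic group the same iteration produces random curves in the boundary.

Second, we use such curves to draw finer and finer graphs. Suppose that $N$ edges of a graph crowd into one ball. We pull them apart at the price of subdividing each into about $N^{1/(p-1)}$ pieces. A one-dimensional space of Assouad dimension less than $p$ has enough room along its edges to pay this price at every scale.

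Building quasi-arcs by corrections on decreasing scales goes back to Tukia \cite{Tuk} and Mackay \cite{Mac08}, and Mackay and Sisto interleave such corrections with detours around obstacles \cite{MS}. Our induction has the same shape, with the other edges of the graph as obstacles. Random routing of graphs is due to Kolmogorov and Barzdin, see \cite{GG}. Other borrowed ideas are credited where they are used.

\subsection{Outline}
Section~\ref{sec-prelim} collects background. In Section~\ref{sec-rule} we construct the random subdivision process, and in Section~\ref{sec-plane} we prove Theorem~\ref{thm-plane}. Random curves in boundaries and in Loewner spaces are found in Section~\ref{sec-curves}. Sections~\ref{sec-graphs} and~\ref{sec-redraw} treat a single scale, in the domain and in the target respectively. The remaining results are proved in Section~\ref{sec-build}.

\subsection{Notation}
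We always write $q=p/(p-1)$. The letter $C$ denotes a constant that may change from line to line, and $x\asymp y$ means $x/C\leq y\leq Cx$. Balls $B(z,r)$ are open. A set is \emph{$t$-separated} if distinct points are at distance at least $t$.

Apart from Cayley graphs, our graphs are finite and simple, with no isolated vertices. Two edges are \emph{disjoint} if they have no common vertex. We write $\Gamma^L$ for the graph obtained by dividing each edge of $\Gamma$ into $L$ edges.

\section{Preliminaries}\label{sec-prelim}

\subsection{Dimensions and boundaries}\label{ssec-dim}
The \emph{Assouad dimension} of a metric space $Y$ is the infimum of those $\alpha$ for which there is a $C$ such that, whenever $t\leq r$, each $t$-separated subset of a ball of radius $r$ has at most $C(r/t)^\alpha$ points. It is finite exactly when $Y$ is doubling.

The space $Y$ has \emph{Nagata dimension at most one} if there is a $c_0$ with the following property \cite[Proposition 2.5]{LS}. For each $r>0$, there are two families $\cU$ and $\cV$ of sets of diameter at most $c_0r$ which together cover $Y$, and such that points in distinct members of the same family are more than $r$ apart.

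An injective map $F:(Y,d)\to(Z,\rho)$ is a \emph{power quasisymmetric embedding} if for some $C\geq1$ and all distinct $y,y',y''$ we have
\[
\frac{\rho(Fy,Fy')}{\rho(Fy,Fy'')}\leq C\max\{t^C,t^{1/C}\},\qquad\text{where } t=\frac{d(y,y')}{d(y,y'')}.
\]

Let $H$ be a non-elementary hyperbolic group. With a visual metric, $\bdry H$ is compact, doubling and uniformly perfect, so quasisymmetric maps defined on it are power quasisymmetric \cite[Theorem 11.3]{Hei}. The (Ahlfors regular) \emph{conformal dimension} $\Cdim\bdry H$ is the infimal Assouad dimension of the quasisymmetrically equivalent metrics \cite[Theorem 14.16]{Hei}. We set it to be zero for elementary groups.

We use two further facts. The Nagata dimension of $\bdry H$ equals its topological dimension \cite{BL}, and it is a quasisymmetric invariant \cite{LS}. Secondly, a power quasisymmetric embedding $\bdry H\to\bdry G$ gives a quasi-isometric embedding $H\to G$ \cite[Theorems 7.4, 8.2]{BS}.

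\subsection{The local lemma}
We use the Lov\'asz local lemma in the following form.

\begin{lemma}\label{lem-lll}
Consider a family of independent random variables and finitely many events. Suppose each event $E$ is determined by a finite, non-empty set $\vbl(E)$ of the variables. If
\[
\sum_{E\,:\,\xi\in\vbl(E)}2^{|\vbl(E)|}\,\PP(E)\leq\frac12
\]
for every variable $\xi$, then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
Let $x(E)=2^{|\vbl(E)|}\PP(E)$. The product of $1-x(E')$ over the events $E'$ that involve a given variable is at least $1/2$. So the product over the events that share a variable with $E$ is at least $2^{-|\vbl(E)|}$. This is the hypothesis of \cite[Lemma 5.1.1]{AS}.
\end{proof}

\section{Random subdivision in Cayley graphs}\label{sec-rule}

In this section $G$ is an infinite, finitely generated group with property $FL^{p_0}$, where $p_0\geq2$. Fix a finite symmetric generating set $S$ containing $1$, so that the elements of word length at most $n$ number at most $|S|^n$. A \emph{path with $\ell$ steps} is a sequence $g_0,\dots,g_\ell$ whose \emph{labels} $g_i^{-1}g_{i+1}$ lie in $S$.

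\subsection{Harmonic functions}
For $u:G\to\R$ and $\eta\in\R$, let
\begin{gather*}
Pu(g)=\frac1{|S|}\sum_{s\in S}u(gs),\qquad \nabla u(g)=\max_{s\in S}|u(gs)-u(g)|,\\
\|u\|_{p,\eta}=\big\|e^{-\eta|\cdot|}u\big\|_p .
\end{gather*}
We call $u$ \emph{harmonic} if $Pu=u$. The group $G$ has property (T) \cite{BFGM}, so it is not amenable. By Kesten's theorem and interpolation, $P$ has norm $\lambda_p=\lambda_q<1$ on $\ell^p(G)$ for $1<p<\infty$. Consequently
\begin{equation}\label{eq-gap}
\|Pu\|_{p,\eta}\leq e^{|\eta|}\lambda_p\|u\|_{p,\eta}.
\end{equation}

The next lemma is a limiting argument of the kind used by Fisher and Margulis, see \cite{BFGM}.

\begin{lemma}\label{lem-liouville}
There are $p>p_0$ and $\eta>0$, with $e^\eta\lambda_p<1$, such that every harmonic function $u$ with $\|\nabla u\|_{p,\eta}<\infty$ is constant.
\end{lemma}

\begin{proof}
We first find $\eta_0>0$ such that the conclusion holds for the norm $\|\cdot\|_{p_0,\eta_0}$. If there is none, then for each $n$ there is a non-constant harmonic function $u_n$ with $\|\nabla u_n\|_{p_0,1/n}<\infty$. Let $V_n$ be the weighted $\ell^{p_0}$ space with this norm. Right translation defines a representation $\pi_n$ on $V_n$ with $\|\pi_n(g)\|\leq e^{|g|/n}$. The cocycle $b_n(g)=u_n(\,\cdot\,g)-u_n$ takes values in $V_n$ and satisfies $\sum_{s\in S}b_n(s)=0$. Normalise it so that $\max_s\|b_n(s)\|=1$.

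An ultraproduct of the spaces $V_n$ is an $L^{p_0}$ space. It carries an isometric representation $\pi$ and a non-zero cocycle $b$ with $\sum_sb(s)=0$. By property $FL^{p_0}$, we have $b(g)=\pi(g)v-v$ for some $v$. Then $v$ is fixed by $|S|^{-1}\sum_s\pi(s)$, which has norm at most $\lambda_{p_0}$ by \eqref{eq-gap}. So $v=0$, a contradiction.

If $p>p_0$ is close enough to $p_0$, then $e^{-\eta_0|\cdot|/2}\in\ell^r(G)$ for $1/r=1/p_0-1/p$. H\"older's inequality gives $\|f\|_{p_0,\eta_0}\leq C\|f\|_{p,\eta}$ for all $\eta\leq\eta_0/2$. Choose such an $\eta>0$ with $e^\eta\lambda_p<1$.
\end{proof}

\subsection{Replacing an edge by a random path}
Recall that $G$ has the \emph{rapid decay property} if there are $C$ and $D$ such that
\begin{equation}\label{eq-rd}
\|f*f'\|_2\leq C(1+n)^D\|f\|_2\|f'\|_2
\end{equation}
whenever $f$ is supported on elements of length at most $n$. Hyperbolic groups have this property \cite{dlH}. By bilinear interpolation with the trivial $\ell^1$ bound, \eqref{eq-rd} then also holds with $\ell^q$ norms for $1\leq q\leq2$.

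\begin{proposition}\label{prop-rule}
Suppose $G$ also has the rapid decay property, and let $p$ be given by Lemma~\ref{lem-liouville}. For every $\eps>0$ there are an integer $L\geq2$, a finitely supported probability measure $\mu$ on $G$, and random paths $\gamma_s$, $s\in S$, such that:
\begin{enumerate}
\item $\gamma_s$ has exactly $L$ steps and runs from $a$ to $sb$, where $a$ and $b$ are independent with law $\mu$;
\item if $\theta(g)$ is the expected number of visits of $\gamma_s$ to $g$, summed over $s\in S$, then $\|\theta^{*n}\|_q\leq\eps^n$ for all $n\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda=e^\eta\lambda_p<1$. Fix $s\in S$, and let $X$ and $X'$ be independent random walks with transition operator $P$, started at $1$ and $s$. We take $\mu$ to be the law of $X_k$, for a large $k$. Constants below do not depend on $k$.

Suppose $\omega:G\to[0,\infty)$ satisfies $\|\omega\|_{p,\eta}\leq1$. Give each step from $g$ to $g'$ the length $\omega(g)+\omega(g')$, and let $d_\omega$ be the resulting path pseudometric. We claim that
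\begin{equation}\label{eq-close}
\EE\,d_\omega(X_k,X'_k)\leq C\lambda^k .
\end{equation}
By \eqref{eq-gap} we have $P^j\omega(g)\leq e^{\eta|g|}\lambda^j$. So a random walk from any point has finite expected length (compare \cite{Kar}). Moreover, the lengths $T_k$ and $T_k'$ of $X$ and $X'$ after time $k$ have expectation at most $C\lambda^k$.

Fix $z\in G$ and let $u=d_\omega(z,\cdot)$, so that $\|\nabla u\|_{p,\eta}<\infty$. Along a random walk from any point $g$, the function $u$ converges almost surely and in $L^1$. The expected limit is
\[
\bar u(g)=\lim_jP^ju(g)=u(g)+\sum_{j\geq0}P^j(Pu-u)(g).
\]
The series converges in the norm $\|\cdot\|_{p,\eta}$. Thus $\bar u$ is harmonic with $\|\nabla\bar u\|_{p,\eta}<\infty$, and so it is a constant $c_z$. By martingale convergence, the limit of $u$ along the walk is almost surely $c_z$. Hence, almost surely, $d_\omega(z,X_j)$ and $d_\omega(z,X'_j)$ have the same limit for every $z$. Taking $z=X_k$ gives $d_\omega(X_k,X'_k)\leq T_k+T'_k$, and \eqref{eq-close} follows.

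Now consider all finitely supported random paths whose pair of endpoints has the law of $(X_k,X'_k)$. Their expected visit counts form a convex set $\mathcal C$ of non-negative functions on $G$. The sum of $\omega$ along a path is at most its length plus the value of $\omega$ at its first point. So by the Hahn--Banach theorem and \eqref{eq-close},
\[
\inf_{f\in\mathcal C}\|f\|_{q,-\eta}
=\sup_{\omega\geq0,\ \|\omega\|_{p,\eta}\leq1}\ \inf_{f\in\mathcal C}\ \sum_gf(g)\omega(g)\leq C\lambda^k .
\]
For each $s$, choose a random path that achieves twice this bound.

Let $L\geq2$ bound the number of steps in all these paths. Lengthen each path to exactly $L$ steps by putting in front of it an independent random walk, followed by the reverse of that walk and by at most one trivial step. This adds at most $3\sum_{j\geq k}P^j\delta_1$ to the expected visit count. By \eqref{eq-gap} we still have $\|\theta\|_{q,-\eta}\leq C\lambda^k$.

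Finally, split $\theta$ over spheres and apply rapid decay in $\ell^q$:
\[
\|\theta*f\|_q\leq C\sum_{n\geq0}(1+n)^De^{-\eta n}\|\theta\|_{q,-\eta}\|f\|_q\leq C\lambda^k\|f\|_q .
\]
It remains to choose $k$ with $C\lambda^k\leq\eps$.
\end{proof}

\subsection{The subdivision process}\label{ssec-process}
We now iterate Proposition~\ref{prop-rule}, starting from a path with $\ell\geq1$ steps. The \emph{cells of generation $k$} are the intervals $[iL^{-k},(i+1)L^{-k}]\subset[0,\ell]$. The path of generation $k$ will have one step for each such cell $I$. We write $F(I)$ for the initial point of this step and $s(I)$ for its label.

To pass to the next generation, attach an independent element of law $\mu$ to each endpoint of a cell. Suppose the ends of $I$ receive $a$ and $b$, and let $s=s(I)$. Replace the step of $I$ by the translate $F(I)\gamma_s$, where $\gamma_s$ is conditioned to run from $a$ to $sb$. This choice is made using one further independent variable attached to $I$. The new paths fit together end to end.

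The following properties are immediate from the construction.
\begin{enumerate}
\item[(S1)] There is an $R$ such that $d(F(I),F(J))\leq R$ whenever $J$ is a child of $I$.
\item[(S2)] If $J\subset I$ is $n$ generations later than $I$, then $F(I)^{-1}F(J)$ is a function of $s(I)$ and of $3n$ of the variables.
\item[(S3)] Given generation $k$, disjoint cells of that generation evolve independently. If $I$ is such a cell, the expected number of cells $J\subset I$ of generation $k+n$ with $F(J)=F(I)g$ is at most $\theta^{*n}(g)$.
\end{enumerate}

\section{Hyperbolic planes in Kazhdan groups}\label{sec-plane}

The subdivision process maps a region of $\HH^2$ to $G$ in a coarsely Lipschitz way. We show that some outcome is a quasi-isometric embedding.

\begin{proof}[Proof of Theorem~\ref{thm-plane}]
Apply Proposition~\ref{prop-rule} with $p_0=2$ and $\eps=1/(16|S|)$, and run the process from a single step. As $q\leq2$, we have $\|\theta^{*n}\|_\infty\leq\|\theta^{*n}\|_2\leq\eps^n$. Constants may depend on $L$ and $S$.

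Given cells $J$ and $J'$, consider the last generation in which they have ancestors $I\supset J$ and $I'\supset J'$ that intersect. (A cell counts as its own ancestor.) Suppose that $J$ and $J'$ are $n_1$ and $n_2$ generations later than this, and let $n=n(J,J')=n_1+n_2$. Identify each cell $J$ with the point $(\min J,|J|)$ of the upper half-plane. Then the hyperbolic distance from $J$ to $J'$ differs from $n\log L$ by a bounded amount. By (S1),
\begin{equation}\label{eq-upper}
d(F(J),F(J'))\leq Rn+1 .
\end{equation}

By (S2), $F(J)^{-1}F(J')$ is a function of the labels $s(I)$, $s(I')$ and of at most $3n$ variables. Let $E(J,J')$ be the event that, for some values of the labels, this element has length at most $n$. The event depends only on those variables. We claim that for fixed $I,I',n_1,n_2$,
\begin{equation}\label{eq-collide}
\sum_{J,J'}\PP(E(J,J'))\leq C(|S|\eps)^n .
\end{equation}
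It suffices to treat one choice of labels. If $n_1$ or $n_2$ is zero, the claim follows from (S3) and the bound on $\|\theta^{*n}\|_\infty$. Otherwise $J$ and $J'$ descend from disjoint children $I_1\subset I$ and $I_2\subset I'$, which can be chosen in at most $L^2$ ways. Condition on their generation, and let $g_i=F(I_i)$. By (S3) and the Cauchy--Schwarz inequality, the expected number of pairs $J,J'$ with $d(F(J),F(J'))\leq n$ is at most
\[
\sum_{|g|\leq n}\ \sum_{x\in G}\theta^{*(n_1-1)}(g_1^{-1}x)\,\theta^{*(n_2-1)}(g_2^{-1}xg)\leq|S|^n\eps^{n-2}.
\]
This proves \eqref{eq-collide}.

For each $n$, a given variable is relevant to at most $C(n+1)^2$ choices of $(I,I',n_1,n_2)$. Choose $n_0\geq1$ with
\[
C\sum_{n\geq n_0}(n+1)^2(8|S|\eps)^n\leq\frac12 .
\]
By Lemma~\ref{lem-lll}, for any $k$ we can avoid all the events with $n\geq n_0$ among the cells of the first $k$ generations. These cells then satisfy
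\[
d(F(J),F(J'))\geq n(J,J')-n_0 .
\]
Together with \eqref{eq-upper}, this gives quasi-isometric embeddings of the regions $[0,1]\times[L^{-k},1]\subset\HH^2$ in $G$, with constants independent of $k$.

These regions contain arbitrarily large balls. As in \cite{BK}, we translate the image of the centre of each ball to $1$ and take a diagonal limit on a net in $\HH^2$.
\end{proof}

\section{Diffuse curves}\label{sec-curves}

Here we isolate the property of a metric space that our embedding theorem needs, and we verify it in two cases.

\begin{definition}\label{def-diffuse}
Let $(Z,\rho)$ be a compact doubling space with more than one point. We say $Z$ has \emph{$p$-diffuse curves} if there are probability measures $\nu_{z,r}$ on $Z$, for $z\in Z$ and $0<r\leq\diam Z$, such that for every $\beta>0$ there is an $A\geq1$ with the following property.

Whenever $\rho(z,z')\leq r$ and $r/2\leq r'\leq2r$, there is a random curve $\gamma$ whose endpoints are independent, with laws $\nu_{z,r}$ and $\nu_{z',r'}$. There is also an event of probability at least $1-\beta$, on which $\gamma$ is called \emph{good}. Good curves lie in $B(z,Ar)$, and the function
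\[
h(w,t)=\PP\big(\gamma\text{ is good and meets }B(w,t)\big)
\]
satisfies, for all $t\leq r$ and all $t$-separated sets $W\subset Z$,
\begin{equation}\label{eq-diffuse}
\Big(\sum_{w\in W}h(w,t)^q\Big)^{1/q}\leq A\,(t/r)^{1/A}.
\end{equation}
\end{definition}

Given $K\geq1$, the bound \eqref{eq-diffuse} also holds for $h(w,Kt)$ and all $t>0$, up to a factor depending on $K$, $A$ and the doubling constant. Indeed, if $Kt\leq r$ we split $W$ into boundedly many $Kt$-separated sets, and otherwise only boundedly many terms are non-zero. We use this without comment.

\subsection{Boundaries of groups}

\begin{proposition}\label{prop-group-diffuse}
Let $G$ be an infinite hyperbolic group with property $FL^{p_0}$, where $p_0\geq2$. Then $\bdry G$ has $p$-diffuse curves for some $p>p_0$.
\end{proposition}

\begin{proof}
Write $(\cdot|\cdot)$ for the Gromov product at $1$. Fix a visual metric $\rho\asymp e^{-\eps_0(\cdot|\cdot)}$, where $\eps_0$ is so small that every chain $x_0,\dots,x_n$ in $G\cup\bdry G$ satisfies $e^{-\eps_0(x_0|x_n)}\leq C\sum_ie^{-\eps_0(x_i|x_{i+1})}$.

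Let $g_{z,r}$ be a point on a geodesic ray from $1$ to $z$ with $e^{-\eps_0|g_{z,r}|}\asymp r$. For pairs as in Definition~\ref{def-diffuse}, the elements $g=g_{z,r}$ and $g'=g_{z',r'}$ are a bounded distance apart. Apply Proposition~\ref{prop-rule} with $\eps=1/(2|S|)$. Run the subdivision process from a path joining $1$ to $g^{-1}g'$ with $\ell$ steps, where $1\leq\ell\leq C$. By (S3), the expected number $\theta_k(x)$ of cells of generation $k$ with $F(I)=x$ satisfies $\|\theta_k\|_q\leq C\eps^k$.

\medskip\noindent\textbf{The curve.}
Let $\mathcal E_m$ be the event that, for all $k$, every cell $I$ of generation $k$ has $|F(I)|\geq k-m$. It fails with probability at most $C\sum_{k>m}|S|^k\eps^k\leq C2^{-m}$.

Assume $\mathcal E_m$ holds; from now on constants may depend on $m$. If $I_0\supset I_1\supset\cdots$ are cells shrinking to a point $\tau$, then (S1) gives $(F(I_k)|F(I_{k+1}))\geq k-C$. So $F(I_k)$ converges to a point $\gamma(\tau)\in\bdry G$, and
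\begin{equation}\label{eq-converge}
(F(I_k)|\gamma(\tau))\geq k-C .
\end{equation}
Neighbouring cells have images at distance at most one, so $\gamma$ is well defined and continuous on $[0,\ell]$. Almost surely some $\mathcal E_m$ holds. The endpoints of $\gamma$ are the limits of independent $\mu$-random walks from $1$ and $g^{-1}g'$. Let $\nu$ be the law of the first limit, and define $\nu_{z,r}=g_{z,r}\nu$. Then the curve $g\gamma$ has the required endpoints.

\medskip\noindent\textbf{Hitting small balls.}
For a large constant $C_0$, let
\[
O(x)=\{\zeta\in\bdry G:(x|\zeta)\geq|x|-C_0\}
\]
be the shadow of $x\in G$. Suppose that $\mathcal E_m$ holds, $|x|=n$ and $\gamma(\tau)\in O(x)$. By \eqref{eq-converge}, $x$ is within distance $C$ of a geodesic from $1$ to $F(I_n)$. This geodesic lies logarithmically close to the set $\{F(I_0),\dots,F(I_n)\}$, by \cite[Proposition III.H.1.6]{BH}. So for some $j$ we have $d(x,F(I_j))\leq D_n$, where $D_n=C\log(n+2)$. By (S1), $j\geq j_n=(n-D_n-C)/R$.

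The probability that $\mathcal E_m$ holds and $\gamma$ meets $O(x)$ is therefore at most $\sum_{j\geq j_n}\sum_{|y|\leq D_n}\theta_j(xy)$. It follows that
\begin{equation}\label{eq-shadow}
\Big(\sum_{|x|=n}\PP\big(\mathcal E_m,\ \gamma\text{ meets }O(x)\big)^q\Big)^{1/q}\leq C|S|^{D_n}\eps^{j_n}\leq Ce^{-n/C}.
\end{equation}
A ball of radius $t\leq\diam\bdry G$ lies in a shadow of diameter at most $Ct$, with $e^{-\eps_0n}\asymp t$. By doubling, $\gamma$ satisfies the estimate \eqref{eq-diffuse} at unit scale on the event $\mathcal E_m$.

\medskip\noindent\textbf{Rescaling.}
For an integer $n_0$, let $Z_0=\{\zeta\in\bdry G:(g^{-1}|\zeta)\leq n_0\}$. Its complement is either empty or contained in one shadow $O(x)$ with $|x|\geq n_0-C$. Call $g\gamma$ good if $\mathcal E_m$ holds and $\gamma\subset Z_0$. By \eqref{eq-shadow}, this has probability at least $1-\beta$ if we choose first $m$ and then $n_0$ large enough.

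Up to additive errors bounded in terms of $n_0$, all $\zeta,\zeta'\in Z_0$ satisfy
\[
(g\zeta|g\zeta')=|g|+(\zeta|\zeta')\qquad\text{and}\qquad(g\zeta|g)=|g| .
\]
So $g$ maps $Z_0$ into a ball $B(z,Ar)$, and multiplies distances in $Z_0$ by $r$ up to a bounded factor. Thus $g\gamma$ satisfies \eqref{eq-diffuse}, after increasing $A$.
\end{proof}

\subsection{Loewner spaces}
In a Loewner space the curves come from a Poincar\'e inequality. The use of the minimax theorem follows \cite{DEKS}.

\begin{proposition}\label{prop-loewner-diffuse}
A $Q$-Loewner space $Z$, with $Q>1$, has $p$-diffuse curves for all $p<Q$ sufficiently close to $Q$.
\end{proposition}

\begin{proof}
The space $Z$ is quasiconvex and supports a $(1,Q)$-Poincar\'e inequality \cite{HK}. By \cite{KZ} it supports a $(1,p)$-Poincar\'e inequality for all $p<Q$ close to $Q$. So if $u$ is Lipschitz with upper gradient $f$, then
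\begin{equation}\label{eq-pointwise}
|u(x)-u(y)|\leq C\rho(x,y)\big(M_pf(x)+M_pf(y)\big),
\end{equation}
where $(M_pf)^p$ is the maximal function of $f^p$ \cite[Theorem 3.2]{HaK}.

Let $\nu_{z,r}$ be the normalised Hausdorff measure on $B(z,r)$. Given a pair as in Definition~\ref{def-diffuse}, rescale the metric and measure so that $r=1$. Take $x\in B(z,r)$, $y\in B(z',r')$, a continuous function $f\geq0$, and $\tau>M_pf(x)+M_pf(y)$. Apply \eqref{eq-pointwise} to the distance from $x$ in the path metric with density $f+\tau$. We obtain a curve from $x$ to $y$ of length at most $C'$, along which $f$ has integral at most $C'\tau$.

Let $\mathcal P$ be the compact convex set of probability measures on $C'$-Lipschitz curves $[0,1]\to Z$ whose endpoints have law $\nu_{z,r}\otimes\nu_{z',r'}$. By the weak type maximal inequality, the mean of $M_pf$ on either ball is at most $C\|f\|_p$. So, by measurable selection, for each $f$ some measure in $\mathcal P$ satisfies
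\begin{equation}\label{eq-plan}
\EE\int_\gamma f-C\|f\|_p\leq0 .
\end{equation}
The left side is affine and lower semicontinuous on $\mathcal P$, and concave in $f$. By the minimax theorem, a single measure satisfies \eqref{eq-plan} for all $f$. We call all its curves good.

Let $t\leq1$, let $W$ be $t$-separated, and take numbers $c_w\geq0$. Let $f=\sum_wc_w\psi_w$, where $\psi_w:Z\to[0,1]$ is continuous, equals $1$ on $B(w,2t)$ and vanishes off $B(w,3t)$. A curve meeting $B(w,t)$ either starts in $B(w,2t)$ or has length at least $t$ there. Hence
\[
\sum_wc_wh(w,t)\leq\EE f(\gamma(0))+\frac1t\,\EE\int_\gamma f\leq\frac Ct\|f\|_p\leq Ct^{Q/p-1}\|c\|_p .
\]
As $Q/p>1$, duality gives \eqref{eq-diffuse}.
\end{proof}

\section{Approximating one-dimensional spaces by graphs}\label{sec-graphs}

Let $(Y,d)$ be a compact metric space of Nagata dimension at most one and Assouad dimension less than $\alpha$, where $\alpha>1$. For each $t>0$ fix a maximal $t$-separated set $Y_t\subset Y$.

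At scale $r$ the space $Y$ looks like a graph, with up to about $\Lambda^\alpha$ points of $Y_{r/\Lambda}$ over each edge. We show that these points can be distributed evenly along the edges, so that little more than $\Lambda^{\alpha-1}$ of them lie over any one place.

\begin{proposition}\label{prop-graphs}
There are constants $\Delta\geq2$ and $C_1\geq1$ such that the following holds. Let $0<\eps<1$, let $\Lambda$ be sufficiently large, and set $L=\lfloor\Lambda^{1-\eps}\rfloor$. For each $r>0$ there is a graph $\Gamma$ of degree at most $\Delta$ with a map $x:V(\Gamma)\to Y_r$. For each $y\in Y$ there are an edge $e(y)$ of $\Gamma$ and a vertex $\pi(y)$ of $\Gamma^L$ lying on $e(y)$. These satisfy:
\begin{enumerate}
\item $x$ is at most $C_1$-to-one, and sends adjacent vertices to points at distance at most $C_1r$;
\item $d(y,x(v))\leq C_1r$ for both endpoints $v$ of $e(y)$;
\item if $d(y,y')\leq C_1r/\Lambda$, then $\pi(y)$ and $\pi(y')$ are equal or adjacent;
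\item each fibre of $\pi$ contains at most $\Lambda^{\alpha-1+2\eps}$ points of $Y_{r/\Lambda}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cU$ and $\cV$ be as in subsection~\ref{ssec-dim}. Take one vertex for each member of either family. Join $U\in\cU$ to $V\in\cV$ if some point is at distance less than $r/4$ from both. Then attach a pendant edge to every vertex, and call the result $\Gamma$. Send each member of $\cU$ or $\cV$, and the tip of its pendant edge, to a point of $Y_r$ within distance $r$ of that member. This defines $x$. The degree bound and (1) follow from doubling.

\medskip\noindent\textbf{A random height function.}
Let $d_\cU(y)$ and $d_\cV(y)$ be the distances from $y$ to $\bigcup\cU$ and $\bigcup\cV$. At least one of them is zero. Set
\[
u_0=\min\{d_\cU,r/4\}-\min\{d_\cV,r/4\}.
\]
We perturb $u_0$ by random bumps on many scales, much as in \cite{NN}. For $0\leq j\leq\lceil\log_2\Lambda\rceil+2$, let $t_j=2^{-j}r$. For $w\in Y_{t_j}$, let $\psi_{j,w}:Y\to[0,1]$ be a $1/t_j$-Lipschitz function that equals $1$ on $B(w,t_j)$ and vanishes off $B(w,2t_j)$. With independent coefficients $\xi_{j,w}$, uniform in $[-1,1]$, define
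\[
u=u_0+c\sum_{j,w}t_j\,\xi_{j,w}\,\psi_{j,w}.
\]
By doubling, we can fix $c>0$, independent of $r$ and $\Lambda$, so that $|u-u_0|\leq r/20$. The function $u$ is $C\log\Lambda$-Lipschitz and takes values in $[-3r/10,3r/10]$.

If $u(y)\leq r/10$, then $y$ is at distance less than $r/4$ from a unique member $U(y)$ of $\cU$. If $u(y)\geq-r/10$, it is likewise close to a unique $V(y)\in\cV$.

Parametrise each edge from $U$ to $V$ by the heights $[-r/10,r/10]$. Parametrise the pendant edge at $U$ by $[-3r/10,-r/10]$, and the one at $V$ by $[r/10,3r/10]$, so that height is continuous on $\Gamma$. Let $e(y)$ be the pendant edge at $U(y)$, the edge from $U(y)$ to $V(y)$, or the pendant edge at $V(y)$, according to the range in which $u(y)$ lies. The edges of $\Gamma^L$ have length $\ell=r/(5L)$. Let $\pi(y)$ be a vertex on $e(y)$ whose height is nearest to $u(y)$.

Property (2) is clear. If $d(y,y')<r/2$, then $U(y)=U(y')$ whenever both are defined, and similarly for $V$. If $d(y,y')\leq C_1r/\Lambda$ and $\Lambda$ is large, then also $|u(y)-u(y')|<\ell$. This gives (3).

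\medskip\noindent\textbf{Small fibres.}
For $o\in Y_r$, let $D_o=Y_{r/\Lambda}\cap B(o,2C_1r)$. Let $E_o$ be the event that $u$ maps more than $\Lambda^{\alpha-1+2\eps}$ points of $D_o$ into some interval of length $\ell$. By (2), property (4) holds if no $E_o$ occurs.

Fix an integer $n\geq1/\eps$; constants may now depend on $n$. Take distinct points $y_1,\dots,y_n\in D_o$, and for $i\geq2$ let $d_i$ be the distance from $y_i$ to $\{y_1,\dots,y_{i-1}\}$. Let $j$ be least with $3t_j\leq d_i$, so that $t_j\asymp d_i$. Some bump of level $j$ equals $1$ at $y_i$ and vanishes at all the earlier points. The bumps so chosen for different $i$ are distinct.

Condition on all the other coefficients, and reveal those of the chosen bumps in order. This shows that
\[
\PP\big(|u(y_i)-u(y_1)|\leq\ell\text{ for all }i\big)\leq\prod_{i=2}^n\frac{C\ell}{d_i}.
\]
Since $\alpha>1$, summing over dyadic annuli gives, for each $y\in D_o$,
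\[
\sum_{y'\in D_o\setminus\{y\}}\frac{\ell}{d(y,y')}\leq\frac{C\ell\Lambda^\alpha}{r}\leq C\Lambda^{\alpha-1+\eps}.
\]
So the expected number of $n$-tuples with $|u(y_i)-u(y_1)|\leq\ell$ for all $i$ is at most $C\Lambda^{\alpha+(n-1)(\alpha-1+\eps)}$. On $E_o$ there are at least $\Lambda^{n(\alpha-1+2\eps)}/C$ such tuples. Hence
\[
\PP(E_o)\leq C\Lambda^{1-\eps-n\eps}\leq C\Lambda^{-\eps}.
\]

Group the coefficients $\xi_{j,w}$ into blocks, according to a point of $Y_r$ nearest to $w$, and treat each block as one variable. Each event depends on boundedly many blocks, and each block affects boundedly many events. For large $\Lambda$, Lemma~\ref{lem-lll} gives an outcome in which no $E_o$ occurs.
\end{proof}

\section{Redrawing graphs}\label{sec-redraw}

In this section $Z$ has $p$-diffuse curves, with $p\geq2$. Fix $\Delta\geq2$. Let $A$ be given by Definition~\ref{def-diffuse} for $\beta=1/(100\Delta)$, and set $\kappa=1/(100A)$. Constants $C$ depend only on $p$, $A$, $\Delta$ and the doubling constant of $Z$.

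\subsection{Drawings}
Random curves may crowd together much more in some parts of $Z$ than in others, so we allow the scale to vary from point to point.

\begin{definition}
A \emph{gauge} is a $\kappa$-Lipschitz function $\sigma:Z\to(0,\diam Z]$. A \emph{$\sigma$-drawing} of a graph $\Gamma$ is a map $\phi:V(\Gamma)\to Z$ such that
\[
\rho(\phi(v),\phi(v'))\leq\min\{\sigma(\phi(v)),\sigma(\phi(v'))\}
\]
for all adjacent $v$ and $v'$. Its \emph{load} is the largest number of vertices sent into a ball $B(z,\sigma(z))$.
\end{definition}

Our aim is the following statement, which trades load for length.

\begin{proposition}\label{prop-redraw}
There is a constant $m_0$ with the following property. Let $\eps>0$, let $N$ be sufficiently large, and let $L\geq N^{1/(p-1)+\eps}$ be an integer. Then there is a $c>0$ such that the following holds.

Suppose $\Gamma$ has degree at most $\Delta$, and $\phi$ is a $\sigma$-drawing of $\Gamma$ of load at most $N$. Then there are a gauge $\sigma'$ with $c\sigma\leq\sigma'\leq\sigma/2$, and a $\sigma'$-drawing $\phi'$ of $\Gamma^L$ of load at most $m_0$, such that:
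\begin{enumerate}
\item if $v'$ lies on an edge of $\Gamma$ with endpoint $v$, then
\[\rho(\phi'(v'),\phi(v))\leq4A\,\sigma(\phi(v));\]
\item if $v'$ and $v''$ lie on disjoint edges of $\Gamma$, then
\[\rho(\phi'(v'),\phi'(v''))\geq100A\,\sigma'(\phi'(v')).\]
\end{enumerate}
\end{proposition}

We first explain how to pass between curves and drawings. For a continuum $K\subset Z$, let $n_\sigma(K)$ be the least number of balls $B(z,\sigma(z))$, $z\in K$, that cover $K$. It depends only on $\sigma|_K$. By doubling, it grows by at most a factor $C$ if $\sigma|_K$ decreases by at most a factor two.

\begin{lemma}\label{lem-tour}
There is a constant $C_2$ such that any two points of a continuum $K$ are joined by a $\sigma$-drawing of a path in $K$, of load at most $C_2$, with between $n_\sigma(K)$ and $C_2n_\sigma(K)$ edges.
\end{lemma}

\begin{proof}
Call $W\subset K$ a \emph{$\sigma$-net} of $K$ if it is maximal subject to $\rho(w,w')\geq\frac14\min\{\sigma(w),\sigma(w')\}$ for $w\neq w'$. The balls $B(w,\sigma(w)/4)$ then cover $K$, and each ball $B(z,2\sigma(z))$ contains boundedly many points of $W$. So $n_\sigma(K)\leq|W|\leq Cn_\sigma(K)$.

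The intersection graph of the covering balls is connected and has bounded degree. Step from the first given point to the centre of a ball containing it. Walk around a spanning tree, follow the tree to a ball containing the second point, and step to that point.
\end{proof}

Conversely, let $\phi$ be a $\sigma$-drawing of load at most $N$ of a graph of degree at most $\Delta$. For each vertex $v$, choose an independent point $\zeta_v$ with law $\nu_{\phi(v),\sigma(\phi(v))}$. Orient each edge $e$, say from $v$ to $v'$, and let $z_e=\phi(v)$ and $r_e=\sigma(z_e)$. Join $\zeta_v$ to $\zeta_{v'}$ by the random curve $\gamma_e$ of Definition~\ref{def-diffuse}, with hitting function $h_e$.

By disintegration, we can take $\gamma_e$, and the event that it is good, to be determined by $\zeta_v$, $\zeta_{v'}$ and one more independent variable. In particular, pairwise disjoint edges have independent curves. As $\sigma$ is $\kappa$-Lipschitz and $Z$ is doubling, we have:
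\begin{enumerate}
\item[$(*)$] For each $z$, the ball $B(z,10A\sigma(z))$ meets $B(z_e,Ar_e)$ for at most $CN$ edges $e$. All of these satisfy $\sigma(z)/2\leq r_e\leq2\sigma(z)$.
\end{enumerate}

\subsection{Spreading, separating and lengthening}
Making $N$ independent curves disjoint in one go would cost too large a power of $N$. We therefore first reduce the load to about $\log N$, and only then separate the edges.

\begin{proof}[Proof of Proposition~\ref{prop-redraw}]
\textbf{Step 1: Spreading.}
Take random curves $\gamma_e$ for $\phi$ as above. Let $H(z,t)=\sum_eh_e(z,t)$ be the expected number of good curves meeting $B(z,t)$, and define
\begin{align*}
\tau(z)&=\sup\{t\leq\sigma(z):H(z,t)\leq1\},\\
\sigma_1(z)&=\inf_{y\in Z}\big(\tau(y)+\kappa\rho(y,z)\big).
\end{align*}
By $(*)$ and \eqref{eq-diffuse}, $H(z,t)\leq CN(t/\sigma(z))^{1/A}$ for $t\leq\sigma(z)$. Hence $\sigma_1$ is a gauge with
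\[
(CN)^{-A}\sigma\leq\sigma_1\leq\tau\leq\sigma .
\]
Let $W$ be a $\sigma_1$-net of $Z$. For $w\in W$, let $B_w=B(w,\sigma_1(w)/4)$ and $h_e(w)=h_e(w,\sigma_1(w)/4)$. Then $\sum_eh_e(w)\leq1$ for every $w$. We claim that for every edge $e$,
\begin{equation}\label{eq-length}
\sum_{w\in W}h_e(w)\leq CN^{1/(p-1)}.
\end{equation}

Any $w$ with $h_e(w)>0$ lies in $B(z_e,2Ar_e)$ and has $\sigma_1(w)\leq2r_e$. For $j\geq0$ and $t=2^{1-j}r_e$, let $W_j$ be the set of such $w$ with $t/2<\sigma_1(w)\leq t$. This set is $t/8$-separated. If $t>\kappa r_e/4$, then $|W_j|\leq C$ by doubling.

Suppose $t\leq\kappa r_e/4$ and $w\in W_j$. There is a point $y$ with $\tau(y)+\kappa\rho(y,w)<2t$. It lies within $r_e/2$ of $w$, so $\sigma(y)\geq r_e/2\geq2t$. As $\tau(y)<2t$, we must have $H(y,2t)>1$. Therefore $H(w,Mt)>1$, where $M=2+2/\kappa$. The balls $B(w,Mt)$ lie in $B(z_e,10Ar_e)$. So $(*)$, \eqref{eq-diffuse} and the triangle inequality in $\ell^q$ give
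\[
|W_j|^{1/q}\leq\Big(\sum_{w\in W_j}H(w,Mt)^q\Big)^{1/q}\leq CN .
\]
Thus $|W_j|\leq CN^q$ for every $j$. By H\"older's inequality and \eqref{eq-diffuse},
\[
\sum_{w\in W_j}h_e(w)\leq|W_j|^{1/p}\Big(\sum_{w\in W_j}h_e(w,t)^q\Big)^{1/q}\leq CN^{q/p}\,2^{-j/A}.
\]
Since $q/p=1/(p-1)$, summing over $j$ proves \eqref{eq-length}.

We now apply Lemma~\ref{lem-lll} to events of two kinds. For each edge $e$, consider the event that $\gamma_e$ is not good or meets more than $CN^{1/(p-1)}/\beta$ of the balls $B_w$. By \eqref{eq-length} and Markov's inequality it has probability at most $2\beta$. These events contribute at most $8\cdot2\beta\Delta<1/4$ to the sum for any variable.

Next let $m=\lceil\log N\rceil$. For each $w\in W$ and each set of $m$ pairwise disjoint edges, consider the event that all their curves are good and meet $B_w$. Its probability is the product of the corresponding numbers $h_e(w)$. By \eqref{eq-length} and the bound $\sum_eh_e(w)\leq1$, these events contribute at most
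\[
\frac{\Delta\,8^m\,CN^{1/(p-1)}}{(m-1)!}
\]
for any variable. This tends to zero as $N\to\infty$.

Fix an outcome in which none of these events occurs. Then all the curves are good, and $n_{\sigma_1}(\gamma_e)\leq CN^{1/(p-1)}$. Each $B_w$ meets fewer than $2\Delta m$ curves, because any $2\Delta m$ edges include $m$ disjoint ones.

Apply Lemma~\ref{lem-tour} to each curve, repeating a point if necessary. We obtain a $\sigma_1$-drawing, of load at most $C\log N$, of a subdivision $\Gamma_1$ of $\Gamma$. In $\Gamma_1$ each edge of $\Gamma$ is divided into at least $3$ and at most $CN^{1/(p-1)}$ edges.

\medskip\noindent\textbf{Step 2: Separating.}
Take new random curves $\gamma_f$ for this drawing of $\Gamma_1$, and let $\delta=(\log N)^{-2A}$. For an ordered pair $f,f'$ of disjoint edges, consider the event that $\gamma_f$ and $\gamma_{f'}$ are good and at distance less than $t=\delta r_f$. By $(*)$, each edge belongs to at most $C\log N$ pairs for which this can happen, and for these $r_f\asymp r_{f'}$.

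Let $W'$ be a maximal $t$-separated subset of $Z$. In this event both curves meet $B(w,2t)$ for some $w\in W'$. The curves are independent and $q\leq2$, so the probability is at most
\[
\sum_{w\in W'}h_f(w,2t)\,h_{f'}(w,2t)\leq\|h_f(\cdot,2t)\|_{\ell^q(W')}\|h_{f'}(\cdot,2t)\|_{\ell^q(W')}\leq C\delta^{1/A}.
\]
Together with the events that a curve is not good, the sum in Lemma~\ref{lem-lll} is at most $8\beta\Delta+C/\log N$. So for large $N$ we can fix an outcome that avoids all these events.

Let $\sigma_2=\kappa\delta\sigma_1/2$. Since $\sigma_1\leq2r_f$ on $\gamma_f$, we have
\begin{equation}\label{eq-separate}
\rho(z,z')\geq\sigma_2(z)/\kappa\quad\text{if }z\in\gamma_f,\ z'\in\gamma_{f'}\text{ and }f,f'\text{ are disjoint}.
\end{equation}
For an edge $e$ of $\Gamma$, let $K_e$ be the union of the curves $\gamma_f$ with $f\subset e$. This is a continuum containing the new points $\zeta_v$ for both endpoints $v$ of $e$. By doubling, if $N$ is large then
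\begin{equation}\label{eq-short}
n_{\sigma_2}(K_e)\leq CN^{1/(p-1)}\delta^{-C}\leq L/C_2 .
\end{equation}

\medskip\noindent\textbf{Step 3: Lengthening.}
Some $K_e$ may be too short to carry $L$ vertices with bounded load. We correct this by shrinking the gauge near one point $o_e\in K_e$. Choose $o_e$ on the curve of the second edge of $\Gamma_1$ in $e$. That edge is disjoint from all edges of $\Gamma_1$ outside $e$. For integers $i_e\geq0$ to be chosen, let
\[
\sigma'(z)=\min\Big\{\sigma_2(z),\ \min_e\big(2^{-i_e}\sigma_2(o_e)+\kappa\rho(z,o_e)\big)\Big\}.
\]
By \eqref{eq-separate}, the restriction of this gauge to $K_e$ depends only on $i_e$. It equals $\sigma_2$ when $i_e=0$, and it decreases by at most a factor two when $i_e$ increases by one.

Applying \eqref{eq-separate} to the first and last edges in $e$ gives $\sigma_2(o_e)\leq2\kappa\diam K_e$. So $K_e$ contains a point at distance $2^{-j}\sigma_2(o_e)$ from $o_e$ for each $0\leq j\leq i_e$. A ball $B(z,\sigma'(z))$ contains at most three of these points, and hence $n_{\sigma'}(K_e)\geq i_e/3$.

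By \eqref{eq-short}, we can therefore take $i_e$ maximal with $n_{\sigma'}(K_e)\leq L/C_2$. Then $n_{\sigma'}(K_e)\geq L/C$ and $i_e\leq3L$. The latter gives $\sigma'\geq2^{-3L}\sigma_2$. So $c\sigma\leq\sigma'\leq\sigma/2$, with $c$ independent of $\Gamma$, $\phi$ and $\sigma$.

Join the two points $\zeta_v$ in $K_e$ by a $\sigma'$-drawing of a path, using Lemma~\ref{lem-tour}. The path has between $L/C$ and $L$ edges. Repeating each point at most $C$ times, we make it have exactly $L$ edges. These paths define $\phi'$.

By \eqref{eq-separate}, no two disjoint edges of $\Gamma_1$ have curves meeting the same ball $B(z,\sigma'(z))$. So this ball meets at most $2\Delta$ of the continua $K_e$. The load of $\phi'$ is therefore bounded by a constant $m_0$ independent of $N$ and $L$.

Property (2) follows from \eqref{eq-separate}. For (1), let $v$ be an endpoint of $e$ and write $t=\sigma(\phi(v))$. The curve $\gamma_e$ of Step 1 lies within $(1+1.01A)t$ of $\phi(v)$, and on it $\sigma_1\leq\sigma\leq1.03t$. So $K_e$ lies within $(1+2.04A)t\leq4At$ of $\phi(v)$.
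\end{proof}

\section{Building the embeddings}\label{sec-build}

We now alternate between the constructions of the last two sections.

\begin{theorem}\label{thm-embed}
Suppose $Z$ has $p$-diffuse curves, with $p\geq2$. Let $Y$ be a compact metric space of Nagata dimension at most one and Assouad dimension less than $p$. Then there is a power quasisymmetric embedding $Y\to Z$.
\end{theorem}

\begin{proof}
Choose $\alpha\in(1,p)$ greater than the Assouad dimension of $Y$. Take $\Delta$ and $C_1$ from Proposition~\ref{prop-graphs}, and then $A$ and $m_0$ from Section~\ref{sec-redraw}. Because $\alpha<p$, there is an $\eps>0$ with
\[
(\alpha-1+3\eps)\Big(\frac1{p-1}+\eps\Big)<1-\eps .
\]
Let $N=\Lambda^{\alpha-1+3\eps}$ and $L=\lfloor\Lambda^{1-\eps}\rfloor$. Fix $\Lambda>2C_1$ so large that Propositions~\ref{prop-graphs} and~\ref{prop-redraw} both apply, and that $\Lambda^\eps\geq m_0C_1$. Rescale $Y$ so that $\diam Y\leq1/\Lambda$. For $k\geq0$, let $\Gamma_k$, $x_k$, $e_k$ and $\pi_k$ be given by Proposition~\ref{prop-graphs} with $r=\Lambda^{-k}$.

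\medskip\noindent\textbf{The drawings.}
We construct gauges $\sigma_k$ and $\sigma_k$-drawings $\phi_k$ of $\Gamma_k^L$ of load at most $m_0$. The graph $\Gamma_0$ has at most $C_1\leq N$ vertices. We obtain $\sigma_0$ and $\phi_0$ by applying Proposition~\ref{prop-redraw} to a constant gauge and a constant map.

Suppose $\phi_k$ is given. By Proposition~\ref{prop-graphs}, the map
\[
\pi_k\circ x_{k+1}:V(\Gamma_{k+1})\to V(\Gamma_k^L)
\]
sends adjacent vertices to equal or adjacent vertices, and is at most $C_1\Lambda^{\alpha-1+2\eps}$-to-one. So $\phi_k\circ\pi_k\circ x_{k+1}$ is a $\sigma_k$-drawing of $\Gamma_{k+1}$ of load at most $N$. Proposition~\ref{prop-redraw} turns it into $\sigma_{k+1}$ and $\phi_{k+1}$.

\medskip\noindent\textbf{The limit map.}
Let $F_k=\phi_k\circ\pi_k:Y\to Z$ and $R_k(y)=\sigma_k(F_k(y))$. Let $v$ be an endpoint of $e_{k+1}(y)$. By Proposition~\ref{prop-graphs}(2) and (3), $\pi_k(x_{k+1}(v))$ is equal or adjacent to $\pi_k(y)$. So Proposition~\ref{prop-redraw}(1) gives
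\[
\rho(F_{k+1}(y),F_k(y))\leq6A\,R_k(y).
\]
As $\sigma_k$ is $\kappa$-Lipschitz and $c\sigma_k\leq\sigma_{k+1}\leq\sigma_k/2$, it follows that
\begin{equation}\label{eq-ratio}
0.9c\,R_k(y)\leq R_{k+1}(y)\leq0.6\,R_k(y).
\end{equation}
Thus $F_k$ converges to a map $F$ with $\rho(F(y),F_k(y))\leq15A\,R_k(y)$.

\medskip\noindent\textbf{Distortion.}
Given $y\neq y'$, choose $k\geq0$ with $\Lambda^{-k-2}<d(y,y')\leq\Lambda^{-k-1}$. The vertices $\pi_k(y)$ and $\pi_k(y')$ are equal or adjacent, so
\[
\rho(F(y),F(y'))\leq32A\,R_k(y).
\]
On the other hand, for $j=k+3$ we have $d(y,y')>2C_1\Lambda^{-j}$. So the edges $e_j(y)$ and $e_j(y')$ are disjoint. By Proposition~\ref{prop-redraw}(2), the points $F_j(y)$ and $F_j(y')$ are at distance at least $100A\max\{R_j(y),R_j(y')\}$. Hence
\[
\rho(F(y),F(y'))\geq70A\,R_j(y)\geq70A\,(0.9c)^3R_k(y).
\]
We have shown that $\rho(F(y),F(y'))\asymp R_k(y)$. With \eqref{eq-ratio}, this implies that $F$ is a power quasisymmetric embedding.
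\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
An elementary group embeds in a geodesic line of $G$, so assume that $H$ is non-elementary. By Proposition~\ref{prop-group-diffuse}, $\bdry G$ has $p_1$-diffuse curves for some $p_1>p$. As $\Cdim\bdry H<p_1$, there is a quasisymmetrically equivalent metric on $\bdry H$ of Assouad dimension less than $p_1$. It has Nagata dimension at most one. Theorem~\ref{thm-embed} gives a power quasisymmetric embedding $\bdry H\to\bdry G$, and hence a quasi-isometric embedding $H\to G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-loewner}]
Choose $p\in(2,Q)$ greater than the Assouad dimension of the given space, and close enough to $Q$ for Proposition~\ref{prop-loewner-diffuse}. Now apply Theorem~\ref{thm-embed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-iff}]
We may assume that $H$ is non-elementary. If $\Cdim\bdry H<Q$, we argue as for Theorem~\ref{thm-main}, using Theorem~\ref{thm-loewner}.

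Conversely, let $f:H\to G$ be a quasi-isometric embedding with limit set $Z_H\subset\bdry G$. Recall that $Z_H$ is \emph{porous} if every ball of radius $r\leq\diam\bdry G$ contains a point at distance at least $r/C$ from $Z_H$. As $\bdry G$ is connected, this condition is quasisymmetrically invariant. If it holds, then $Z_H$ has Assouad dimension less than $Q$ in the Ahlfors $Q$-regular metric \cite[Lemma 3.12]{BHR}, and so $\Cdim\bdry H<Q$.

Otherwise, in the visual metric there are balls $B(z_n,r_n)$ all of whose points are within $r_n/n$ of $Z_H$. Choose $g_n$ on a ray from $1$ to $z_n$ with $e^{-\eps_0|g_n|}\asymp r_n/\sqrt n$. For large $n$, each point within distance $(\log n)/(4\eps_0)$ of $g_n$ is uniformly close to a ray from $1$ ending in $B(z_n,r_n)$. It is then uniformly close to a ray ending in $Z_H$, and hence to $f(H)$.

Choose $h_n\in H$ with $f(h_n)$ at bounded distance from $g_n$. A subsequence of the maps $h\mapsto g_n^{-1}f(h_nh)$ converges pointwise. The limit is a quasi-isometric embedding with coarsely dense image, so $H$ is quasi-isometric to $G$.
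\end{proof}

\end{document}
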